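\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hr}{H^1_{\mathrm{rad}}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Vin}{V_{\mathrm{in}}}
\newcommand{\Vout}{V_{\mathrm{out}}}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conclusion}[theorem]{Conclusion}
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness for the Choquard equation]{The $J$-Operator and Uniqueness\\ for the Choquard Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that the Choquard equation $-\Delta u+u=(|x|^{\alpha-d}*|u|^p)|u|^{p-2}u$ in $\R^d$ has exactly one positive finite-energy solution up to translations, and that this solution is nondegenerate. The result holds in every dimension, for every $0<\alpha<d$, and for every subcritical $p\ge2$. The proof follows the principle behind the $J$-method for nonlinear eigenvector problems: by homogeneity, a solution is an eigenfunction of the Jacobian, and the remaining spectrum governs a normalized inverse iteration. A correlation inequality for Riesz kernels takes the place of Sturm's oscillation theory and yields a radial spectral gap at every positive solution. All radial fixed points of the iteration are therefore attracting, and there can be only one. As a further consequence, the iteration converges linearly from every nonzero, nonnegative initial value.
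\end{abstract}
\maketitle

\section{Introduction}
We consider real-valued solutions $u\in H^1(\R^d)$ of the Choquard equation
\begin{equation}\label{eq:C}
-\Delta u+u=\big(K*|u|^p\big)|u|^{p-2}u,\qquad K(x):=|x|^{\alpha-d}.
\end{equation}
Throughout, the parameters satisfy
\begin{equation}\label{eq:range}
d\ge1,\qquad 0<\alpha<d,\qquad p\ge2,\qquad (d-2)\,p<d+\alpha .
\end{equation}
The last condition is necessary for the existence of nontrivial solutions~\cite{MVS13}. For $d=3$ and $\alpha=p=2$, equation~\eqref{eq:C} describes Pekar's polaron and the stationary states of the Schr\"odinger--Newton system. In general, it describes the standing waves of the generalized Hartree equation.

Existence, regularity, symmetry, and decay of ground states are well understood~\cite{MVS13}. Their uniqueness and nondegeneracy for general $(d,\alpha,p)$ is a long-standing open problem, cf.~the survey~\cite{MVS17}. For $d=3$ and $\alpha=p=2$, uniqueness goes back to Lieb~\cite{Lie77}. It was extended to all positive solutions in~\cite{MaZ10}, and nondegeneracy was shown in~\cite{Len09,WeW09}, see also~\cite{ToM99}. Other dimensions with $\alpha=p=2$ are treated in~\cite{CSV08,WaY17}. These works use Newton's theorem to reduce the problem to ordinary differential equations. Further results are perturbative, such as those for $d=3$, $\alpha=2$, and $p$ close to $2$ in~\cite{Xia16} and for $\alpha$ close to $0$ or $d$ in~\cite{Seo19}. For $\alpha=2$ and a range of exponents $p>2$, local uniqueness is obtained in~\cite{GTV24}. We are not aware of a non-perturbative result for $\alpha\ne2$, although we have not been able to check the most recent preprints. The main obstacle is that the linearized operator is nonlocal, so that Sturm's theory does not control the sign changes of its eigenfunctions.

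Our approach originates in numerical analysis. The \emph{$J$-method} of Jarlebring, Kvaal, and Michiels~\cite{JKM14} was developed in Hilbert spaces by Altmann, Henning, and Peterseim~\cite{AHP21} for the Gross--Pitaevskii problem. It rests on Euler's identity, which turns a solution of a homogeneous eigenvector problem into an eigenfunction of the Jacobian $J$. In~\cite{AHP21}, the other eigenvalues of the shifted Jacobian determine the local behavior of a normalized inverse iteration, and a monotone energy determines its global behavior. We use this scheme to count solutions.

This paper shows that, under~\eqref{eq:range}, equation~\eqref{eq:C} has exactly one positive solution $Q$ up to translations (Theorem~\ref{thm:unique}). The linearization at $Q$ has Morse index one, and its kernel is spanned by $\partial_1Q,\dots,\partial_dQ$ (Theorem~\ref{thm:nondeg}). Neither radial symmetry nor minimality is assumed. The central step, in Section~\ref{sec:spectrum}, is that a suitably shifted inverse iteration for $J$ at a positive solution $u$ preserves the radial monotonicity of $\xi/u$. This follows from a correlation inequality which holds for every Riesz kernel. Section~\ref{sec:global} also proves global linear convergence of the nonlinear iteration (Theorem~\ref{thm:global}). The range $(d+\alpha)/d<p<2$, in which ground states exist as well, is not covered.

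Several ingredients have well-known ancestors. The use of the dilation mode and of the monotonicity of $ru'/u$ comes from the theory of the local equation~\cite{Kwo89,CGNT07}, cf.~also~\cite{FrL13}. Monotone second eigenfunctions are familiar from monotone Markov chains~\cite{KeK77}, and our correlation inequality is an instance of positive quadrant dependence~\cite{Leh66}. Up to normalization, the nonlinear iteration is Petviashvili's method~\cite{Pet76}. For local nonlinearities, its local convergence is analyzed in~\cite{PeS04} and its subsequential convergence on bounded domains in~\cite{OSSS16}.

\section{Definition of the iteration and its Jacobian}\label{sec:def}

\subsection{Nonlinear eigenvector problem}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $H^1=H^1(\R^d)$, and $\|\cdot\|_s$ for the $L^s$-norm. The subspace of radial functions (even functions if $d=1$) is $\Hr$, and radial functions are identified with their profiles in $r=|x|$. Balls $B_r$ are centered at the origin. Set
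\[
\kappa:=\frac{d-\alpha}2,\qquad m:=\frac{2dp}{d+\alpha},\qquad D(f,g):=\iint K(x-y)f(x)g(y)\dd x\dd y .
\]
By~\eqref{eq:range}, $m>2$ is a subcritical Sobolev exponent. The form $D$ is positive definite, and it is bounded on $L^{m/p}$ by the Hardy--Littlewood--Sobolev inequality~\cite[Ch.~4 and~5]{LiL01}. We define
\[
\Phi(u):=\frac1{2p}D(|u|^p,|u|^p),\qquad \langle F(u),\eta\rangle:=D(|u|^p,|u|^{p-2}u\,\eta).
\]
Then $F=\nabla\Phi$, and~\eqref{eq:C} reads $F(u)=u$. The map $F\colon L^m\to H^1$ is uniformly continuous on bounded sets. By Rellich's theorem, it is also weakly sequentially continuous on $H^1$.

\subsection{Linearization and the $J$-operator}
Since $p\ge2$, the map $F$ has a Fr\'echet derivative $J(u):=F'(u)\colon H^1\to H^1$, which is uniformly continuous on bounded sets of $H^1$. It is given by
\begin{equation}\label{eq:J}
\langle J(u)\xi,\eta\rangle=(p-1)D(|u|^p,|u|^{p-2}\xi\eta)+p\,D(|u|^{p-2}u\,\xi,|u|^{p-2}u\,\eta),
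\end{equation}
with $|u|^0:=1$. Thus $J(u)$ is self-adjoint and nonnegative, and $\Phi$ is convex. As $F$ is homogeneous of degree $2p-1$, Euler's identity gives
\begin{equation}\label{eq:Euler}
J(u)u=(2p-1)F(u).
\end{equation}
In particular, a solution $u$ is an eigenfunction of $J(u)$ with eigenvalue $2p-1$. The linearization of~\eqref{eq:C} at $u$ is $I-J(u)$.

\subsection{The normalized inverse iteration}
Given $u^0\in H^1$ with $\|u^0\|=1$, we iterate
\begin{equation}\label{eq:iter}
u^{n+1}:=\phi(u^n),\qquad \phi(u):=\frac{F(u)}{\|F(u)\|}.
\end{equation}
Each step requires one inversion of $-\Delta+1$ and preserves nonnegativity. A fixed point $v$ satisfies $F(v)=cv$ with $c>0$, so exactly one positive multiple of $v$ solves~\eqref{eq:C}. The following estimate is standard for power methods applied to convex functions, cf.~\cite{JNRS10}.

\begin{lemma}\label{lem:mono}
There are constants $c,C>0$, depending on $u^0$, such that $c\le\|F(u^n)\|\le C$ and
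\[
\Phi(u^{n+1})-\Phi(u^n)\ge c\,\|u^{n+1}-u^n\|^2 .
\]
In particular, $\|u^{n+1}-u^n\|\to0$.
\end{lemma}
\begin{proof}
By convexity,
\[
\Phi(u^{n+1})-\Phi(u^n)\ge\langle F(u^n),u^{n+1}-u^n\rangle=\tfrac12\|F(u^n)\|\,\|u^{n+1}-u^n\|^2 .
\]
Hence $\|F(u^n)\|\ge\langle F(u^n),u^n\rangle=2p\,\Phi(u^n)\ge2p\,\Phi(u^0)>0$. Finally, $F$ and $\Phi$ are bounded on the unit sphere.
\end{proof}

\section{Properties of positive solutions}\label{sec:prop}
In this section and the next, $u\in H^1$ is an arbitrary nonnegative, nonzero solution of~\eqref{eq:C}. We abbreviate
\[
\rho:=u^p,\qquad V:=K*\rho,\qquad q:=Vu^{p-2},\qquad J:=J(u),
\]
so that $-\Delta u+u=qu$.

By~\cite[Prop.~4.1]{MVS13}, every $H^1$-solution belongs to $L^1\cap C^2$ and to $W^{2,s}$ for all $1<s<\infty$. The strong maximum principle gives $u>0$. Since $\rho,\nabla\rho\in L^1\cap L^\infty$, the potential $V$ is $C^1$ with bounded gradient, and $V$ and $q$ vanish at infinity. Comparison with $e^{-|x|/2}$ and interior gradient estimates now give
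\begin{equation}\label{eq:decay}
u+|\nabla u|\le Ce^{-|x|/2},\qquad V\le C(1+|x|)^{-2\kappa}.
\end{equation}
By Rellich's theorem, the maps $\xi\mapsto\sqrt q\,\xi\in L^2$ and $\xi\mapsto u^{p-1}\xi\in L^{m/p}$ are compact on $H^1$. Hence $J$ is compact.

\subsection{Symmetry}
We use moving planes as in~\cite{MaZ10}, and include the argument in order to cover the whole range~\eqref{eq:range}. Fix a unit vector $e$ and $\lambda\in\R$. Let $\Sigma_\lambda:=\{x\cdot e>\lambda\}$, let $x^\lambda$ be the reflection of $x$ in $\partial\Sigma_\lambda$, and put $f_\lambda(x):=f(x^\lambda)$. For $x\in\Sigma_\lambda$ we have
\begin{equation}\label{eq:refl}
V(x)-V_\lambda(x)=\int_{\Sigma_\lambda}\big(K(x-y)-K(x-y^\lambda)\big)\big(\rho(y)-\rho_\lambda(y)\big)\dd y,
\end{equation}
and the first factor is positive. The same formula shows that convolutions of nonnegative, radially nonincreasing functions are radially nonincreasing.

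\begin{lemma}\label{lem:sym}
After a translation, $u$ is radial and nonincreasing, and $q$ is strictly decreasing.
\end{lemma}
\begin{proof}
Let $w_\lambda:=(u-u_\lambda)^+\chi_{\Sigma_\lambda}\in H^1$ and $A_\lambda:=\{w_\lambda>0\}$. By~\eqref{eq:refl} and $p\ge2$, we have on $A_\lambda$
\[
Vu^{p-1}-V_\lambda u_\lambda^{p-1}\le(p-1)\,q\,w_\lambda+p\,u^{p-1}K*(u^{p-1}w_\lambda).
\]
Testing the equation for $u-u_\lambda$ with $w_\lambda$ gives $\|w_\lambda\|^2\le\langle Jw_\lambda,w_\lambda\rangle$. Consequently, there is no sequence $\lambda_n$ with $w_{\lambda_n}\ne0$ and $\chi_{A_{\lambda_n}}\to0$ a.e. Indeed, $w_{\lambda_n}/\|w_{\lambda_n}\|$ would tend weakly to zero, which contradicts the compactness of $J$.

In particular, $w_\lambda=0$ for large $\lambda$. Let $\lambda_0$ be the infimum of all $\lambda$ such that $w_{\lambda'}=0$ for $\lambda'\ge\lambda$. It is finite because $u$ is positive and decays. In $\Sigma_{\lambda_0}$ we have $u\le u_{\lambda_0}$, hence $V\le V_{\lambda_0}$ and $(-\Delta+1)(u_{\lambda_0}-u)\ge0$. If $u\not\equiv u_{\lambda_0}$, then $u<u_{\lambda_0}$ in $\Sigma_{\lambda_0}$ by the strong maximum principle. This gives $\chi_{A_\lambda}\to0$ a.e.\ as $\lambda\uparrow\lambda_0$ and contradicts the definition of $\lambda_0$. Thus $u$ is symmetric about $\partial\Sigma_{\lambda_0}$ and nonincreasing in the direction $e$ on $\Sigma_{\lambda_0}$.

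Every plane of symmetry contains the center of mass of $u$, which we move to the origin. Since $e$ was arbitrary, $u$ is radial and nonincreasing. For $\lambda>0$ we have $\rho\le\rho_\lambda$ and $\rho\not\equiv\rho_\lambda$ in $\Sigma_\lambda$. By~\eqref{eq:refl}, $V$ is strictly decreasing, and so is $q=Vu^{p-2}$.
\end{proof}

From now on $u$ is radial. The equation $u''+\frac{d-1}ru'=(1-q)u$ shows that its second derivatives decay exponentially as well.

\subsection{The dilation mode}
We set
\[
\zeta:=x\cdot\nabla u\in\Hr,\qquad \theta:=-\frac\zeta u=-\frac{ru'}u .
\]
The function $u^\tau(x):=u(\tau x)$ solves $-\Delta u^\tau+\tau^2u^\tau=\tau^{2+\alpha}(K*(u^\tau)^p)(u^\tau)^{p-1}$. Differentiation at $\tau=1$ yields
\begin{equation}\label{eq:dil}
\langle\zeta-J\zeta,\eta\rangle=(2+\alpha)\langle u,\eta\rangle-2\int u\eta\dd x\qquad\text{for all }\eta\in H^1 .
\end{equation}
To show that $\theta$ is monotone, we first determine the sign of a truncated virial.

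\begin{lemma}\label{lem:virial}
The function $M(R):=\int_0^R\rho\,(rV'+\kappa V)\,r^{d-1}\dd r$ satisfies $M(R)\ge0$ and $M(\infty)=0$.
\end{lemma}
\begin{proof}
For $\tau>0$ put
\[
W_\tau(x):=\tau^\kappa V(\tau x)=\int\rho(y)\big(\tau|x|^2+\tau^{-1}|y|^2-2x\cdot y\big)^{-\kappa}\dd y .
\]
Let $\tau>1$ and write $\int_{B_R}\rho\,(W_\tau-W_{1/\tau})\dd x$ as a double integral. The contribution of $y\in B_R$ vanishes, as is seen by exchanging $x$ and $y$. For $|y|\ge R\ge|x|$, the integrand is nonnegative because $\tau|x|^2+\tau^{-1}|y|^2\le\tau^{-1}|x|^2+\tau|y|^2$. The integral is therefore nonnegative, and it is zero if $R=\infty$. Dividing by $\tau-1$ and letting $\tau\downarrow1$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:theta}
We have $\theta'(r)>0$ for all $r>0$.
\end{proposition}
\begin{proof}
The radial equation gives $r\theta'=\theta^2-(d-2)\theta+r^2(q-1)$. Hence
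\[
P:=r^{d-1}u^2\theta'=r^d(u')^2+(d-2)r^{d-1}uu'+r^d(q-1)u^2
\]
satisfies $P(0)=P(\infty)=0$ and $P'=r^{d-1}u^2(2q+rq'-2)$. We insert $u^2q'=\rho V'+\frac{p-2}pV\rho'$ and integrate the term containing $\rho'$ by parts. With $\beta:=(d+\alpha-(d-2)p)/p>0$, this gives
\[
P(R)=\frac{p-2}p\,R^dV(R)\rho(R)+\frac2p\,M(R)+\int_0^R(\beta q-2)\,u^2r^{d-1}\dd r .
\]
Letting $R\to\infty$ shows that the last integral vanishes for $R=\infty$. Since $\beta q-2$ is strictly decreasing, that integral is positive for $0<R<\infty$. The other two terms are nonnegative.
\end{proof}

\section{The spectrum of the $J$-operator}\label{sec:spectrum}

\subsection{A correlation inequality}
Let $Z:=D(\rho,\rho)$, and let $(X,Y)$ be a pair of random points in $\R^d$ with joint density $Z^{-1}\rho(x)K(x-y)\rho(y)$. This density is symmetric, and both marginals have the density $Z^{-1}V\rho=Z^{-1}qu^2$.

\begin{lemma}\label{lem:corr}
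If $f$ and $g$ are radial, nonincreasing, and square integrable with respect to $qu^2\dd x$, then
\[
\Cov(f(X),g(X))\ge0\qquad\text{and}\qquad\Cov(f(X),g(Y))\ge0 .
\]
\end{lemma}
\begin{proof}
The first estimate is Chebyshev's inequality. For the second, note that $f$ and $g$ are $L^2$-limits of constants plus positive combinations of indicator functions of balls. It thus suffices to treat $f=\chi_{B_s}$ and $g=\chi_{B_t}$. By the symmetry of the density, we may assume that $s\le t$. Put
\[
\Vin:=K*(\rho\chi_{B_t}),\qquad\Vout:=V-\Vin,\qquad h:=\Vin/V,
\]
so that $h(x)=\mathbb P(Y\in B_t\mid X=x)$. We claim that $h$ is nonincreasing on $(0,t)$.

Let $\alpha\le2$. Then $\Delta K=2\kappa(2-\alpha)|x|^{-2\kappa-2}\ge0$ away from the origin. Thus $\Vout$ is radial and subharmonic in $B_t$, and hence nondecreasing there. Since $\rho\chi_{B_t}$ is radially nonincreasing, so is $\Vin$. The claim follows.

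Let $\alpha>2$. For a unit vector $e$, the spherical integral of the kernel is
\[
k(r,\ell):=\int_{\Sph}K(re-\ell\omega)\dd\omega=(2r\ell)^{-\kappa}H(\log r-\log\ell),
\]
where $H$ is log-concave by Lemma~\ref{lem:H} in the appendix. Therefore $k(r_1,\ell_1)k(r_2,\ell_2)\ge k(r_2,\ell_1)k(r_1,\ell_2)$ for $r_1<r_2$ and $\ell_1<\ell_2$. Integration over $\ell_1<t<\ell_2$ against the radial weights gives $\Vin(r_1)\Vout(r_2)\ge\Vin(r_2)\Vout(r_1)$, which is the claim.

By the claim, $\mathbb P(Y\in B_t\mid X\in B_s)\ge\mathbb P(Y\in B_t\mid X\in B_t)$. Moreover, with $g_0:=\chi_{B_t}-\mathbb P(Y\in B_t)$,
\[
\Cov(\chi_{B_t}(X),\chi_{B_t}(Y))=Z^{-1}D(\rho g_0,\rho g_0)\ge0 .
\]
This means that $\mathbb P(Y\in B_t\mid X\in B_t)\ge\mathbb P(Y\in B_t)$. The two inequalities together prove the lemma.
\end{proof}

Note that the proof needs no monotonicity of $h$ outside $B_t$. This is what makes the case $\alpha<2$ accessible.

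\subsection{The shifted inverse iteration}
We subtract the potential $q$ from both sides of the linearized equation. This shift turns $u$ into a zero mode of the left-hand side. More precisely, we write $\langle\xi-J\xi,\eta\rangle=a(\xi,\eta)-b(\xi,\eta)$ with
\begin{align*}
a(\xi,\eta)&:=\langle\xi,\eta\rangle-\int q\,\xi\eta\dd x=\int u^2\,\nabla\frac\xi u\cdot\nabla\frac\eta u\dd x,\\
b(\xi,\eta)&:=(p-2)\int q\,\xi\eta\dd x+p\,D(u^{p-1}\xi,u^{p-1}\eta).
\end{align*}
The second expression for $a$ is the usual ground state representation. It follows from $-\Delta u+u=qu$ for compactly supported functions and extends to $H^1$ by density. Consider the space
\[
\mathcal X:=\{\xi\in\Hr:\ \langle\xi,u\rangle=0\}=\Big\{uf\in\Hr:\ \int qu^2f\dd x=0\Big\}.
\]
The form $a$ is a compact perturbation of the inner product, it is nonnegative, and $a(\xi,\xi)=0$ only for multiples of $u$. Hence $a$ is an equivalent inner product on $\mathcal X$. We define $S\colon\mathcal X\to\mathcal X$ by
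\begin{equation}\label{eq:S}
a(S\xi,\eta)=b(\xi,\eta)\qquad\text{for all }\eta\in\mathcal X .
\end{equation}
We have $a(\cdot,u)=0$, and Euler's identity~\eqref{eq:Euler} gives $b(\xi,u)=(2p-2)\langle\xi,u\rangle=0$ for $\xi\in\mathcal X$. Thus~\eqref{eq:S} holds for all $\eta\in\Hr$. The operator $S$ is compact, and it is self-adjoint and positive definite with respect to $a$. Let $\nu>0$ be its largest eigenvalue, and consider the closed convex cone
\[
\cC:=\{uf\in\mathcal X:\ f\text{ is nonincreasing}\}.
\]

\begin{lemma}\label{lem:cone}
We have $S(\cC)\subset\cC$, and $\cC$ contains an eigenfunction of $S$ with eigenvalue $\nu$.
\end{lemma}
\begin{proof}
Let $\xi=uf\in\cC$ and $S\xi=ug$. For $0\le\omega\in C_c^\infty(0,\infty)$, put $\psi(r):=\int_r^\infty\omega$ and test~\eqref{eq:S} with $u\psi$. Since $f(X)$ has mean zero, Lemma~\ref{lem:corr} gives
\begin{align*}
-|\Sph|\int_0^\infty u^2g'\omega\,r^{d-1}\dd r
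&=Z(p-2)\Cov(f(X),\psi(X))\\
&\quad+Zp\,\Cov(f(X),\psi(Y))\ \ge\ 0 .
\end{align*}
Hence $g'\le0$, that is, $S\xi\in\cC$.

Every smooth, compactly supported radial function is a difference of two bounded, nonincreasing Lipschitz functions. After subtracting mean values, we see that $\cC-\cC$ is dense in $\mathcal X$. Some $\xi\in\cC$ therefore has a nonzero $a$-orthogonal projection onto the eigenspace of $\nu$. The iterates $\nu^{-n}S^n\xi\in\cC$ converge to this projection.
\end{proof}

\subsection{Spectral gap and nondegeneracy}
It remains to test the dilation identity with the monotone eigenfunction.

\begin{theorem}[radial spectral gap]\label{thm:gap}
The space $\mathcal X$ is invariant under $J$, and $\mu(u):=\|J|_{\mathcal X}\|<1$.
\end{theorem}
\begin{proof}
The invariance follows from~\eqref{eq:Euler}. Let $\xi=uf\in\cC$ be the eigenfunction of Lemma~\ref{lem:cone}. Then $b(\xi,\zeta)=\nu\,a(\xi,\zeta)$, and~\eqref{eq:dil} with $\eta=\xi$ gives
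\begin{equation}\label{eq:key}
(1-\nu)\,a(\xi,\zeta)=-2\int u^2f\dd x .
\end{equation}
The function $f$ is nonincreasing and not constant. By Proposition~\ref{prop:theta},
\[
a(\xi,\zeta)=-\int u^2f'\theta'\dd x>0 .
\]
Since $\int qu^2f\dd x=0$, there is an $r_0\in(0,\infty)$ with $f\ge0$ on $(0,r_0)$ and $f\le0$ on $(r_0,\infty)$. As $q$ is strictly decreasing,
\[
-q(r_0)\int u^2f\dd x=\int\big(q-q(r_0)\big)u^2f\dd x>0 .
\]
Hence~\eqref{eq:key} implies $\nu<1$. For all $\eta\in\mathcal X$ we conclude that
\[
\|\eta\|^2-\langle J\eta,\eta\rangle\ge(1-\nu)\,a(\eta,\eta)\ge c\,\|\eta\|^2
\]
with some $c>0$. Since $J\ge0$, the assertion follows.
\end{proof}

Nonradial functions are handled by a Perron--Frobenius argument in the spirit of~\cite{Len09}.

\begin{theorem}[nondegeneracy]\label{thm:nondeg}
Assume~\eqref{eq:range} and let $u\in H^1$ be a positive solution of~\eqref{eq:C}. Then
\[
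\ker(I-J)=\operatorname{span}\{\partial_1u,\dots,\partial_du\}.
\]
The only eigenvalue of $J$ above $1$ is $2p-1$, and it is simple. In particular, $I-J$ has Morse index one.
\end{theorem}
\begin{proof}
Fix a unit vector $e$. Translation invariance gives $J\partial_eu=\partial_eu$. The functions that are odd under the reflection $x\mapsto x^0$ in $\partial\Sigma_0$ form an invariant subspace of $J$. On this subspace,
\begin{align*}
\tfrac12\langle J\xi,\eta\rangle&=(p-1)\int_{\Sigma_0}q\,\xi\eta\dd x\\
&\quad+p\iint_{\Sigma_0\times\Sigma_0}\big(K(x-y)-K(x-y^0)\big)(u^{p-1}\xi)(x)\,(u^{p-1}\eta)(y)\dd x\dd y,
\end{align*}
and the kernel is positive. If $\xi$ changes sign in $\Sigma_0$, then replacing it by $|\xi|$ there preserves $\|\xi\|$ and strictly increases $\langle J\xi,\xi\rangle$. Every odd eigenfunction for the largest odd eigenvalue therefore has one sign in $\Sigma_0$. Two odd eigenfunctions with one sign in $\Sigma_0$ satisfy $\langle J\xi,\eta\rangle\ne0$ and cannot be orthogonal. Since $\partial_eu\le0$ in $\Sigma_0$, the largest odd eigenvalue equals $1$, and its eigenspace is spanned by $\partial_eu$.

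Now let $\xi$ be an eigenfunction of $J$ with eigenvalue at least $1$ that is orthogonal to $\partial_1u,\dots,\partial_du$. For every $e$, the odd part of $\xi$ satisfies the same eigenvalue equation and is orthogonal to $\partial_eu$, so it vanishes. Thus $\xi$ is radial, and by Theorem~\ref{thm:gap} it is a multiple of $u$.
\end{proof}

\section{Uniqueness and global convergence}\label{sec:global}

\subsection{Uniqueness}
Let $\cK$ be the set of all nonnegative, radially nonincreasing $v\in H^1$ with $\|v\|=1$. It is closed. It is also connected, because normalized convex combinations of its elements belong to it. The Green's function of $-\Delta+1$ is positive and radially decreasing, so $\phi(\cK)\subset\cK$.

\begin{theorem}[uniqueness]\label{thm:unique}
Assume~\eqref{eq:range}. Then~\eqref{eq:C} has exactly one positive radial solution $Q\in H^1$. Every nonnegative, nonzero solution in $H^1$ is a translate of $Q$.
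\end{theorem}
\begin{proof}
By Lemma~\ref{lem:sym}, it suffices to show that $\phi$ has exactly one fixed point in $\cK$.

We first show that every fixed point $v\in\cK$ is attracting. Let $F(v)=cv$, and let $u=c^{-1/(2p-2)}v$ be the associated solution. By homogeneity, $J(v)=cJ(u)$. Hence
\[
\phi'(v)\xi=J(u)\xi-\langle J(u)\xi,v\rangle\,v .
\]
By~\eqref{eq:Euler}, this operator annihilates $v$ and coincides with $J(u)$ on $\mathcal X$. Its norm on $\Hr$ is therefore $\mu(u)<1$. Given $\mu(u)<\mu'<1$, we obtain $\|\phi(w)-v\|\le\mu'\|w-v\|$ for all $w\in\cK$ close to $v$. Since $\phi$ is continuous, the set of initial values in $\cK$ whose iterates converge to $v$ is relatively open.

Next, let $u^0\in\cK$ be arbitrary. All $w\in\cK$ satisfy $w(r)\le Cr^{-d/2}$. Together with Rellich's theorem and $m>2$, this shows that $\cK$ is precompact in $L^m$. The map $F\colon L^m\to H^1$ is uniformly continuous on bounded sets, and $\|F(u^n)\|\ge c$. Hence $(u^n)$ has an accumulation point in $H^1$. By Lemma~\ref{lem:mono} this point is a fixed point, and since it is attracting, the whole sequence converges to it.

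Thus $\cK$ is the disjoint union of the basins of attraction of the fixed points. These basins are nonempty and relatively open, and $\cK$ is connected. There is consequently exactly one.
\end{proof}

\begin{conclusion}
The maximizers of $\Phi(u)/\|u\|^{2p}$ over the nonzero real-valued functions in $H^1$, that is, the ground states up to normalization, are precisely the nonzero multiples of the translates of $Q$.
\end{conclusion}
\begin{proof}
A maximizer $u$ exists~\cite{MVS13}, and every maximizer is a multiple of a solution, hence continuous. Since $|u|$ is a maximizer too, it is a positive multiple of a translate of $Q$. In particular, $u$ has no zeros and does not change sign.
\end{proof}

\subsection{Convergence from arbitrary nonnegative initial values}
Without symmetry, the iterates could split into copies of $Q$ that drift apart. We exclude this by means of the attraction between such copies, an idea used for parabolic equations in~\cite{FeP97}. Let $\cE(v):=\frac12\|v\|^2-\Phi(v)$, so that $\nabla\cE(v)=v-F(v)$.

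We need the profile decomposition in $H^1$, cf.~\cite{HmK05}. Every bounded sequence has a subsequence $(v^n)$ for which there are points $y_j^n$ and functions $U_j$, $j\ge1$, with the following properties: $|y_i^n-y_j^n|\to\infty$ for $i\ne j$, $v^n(\cdot+y_j^n)\rightharpoonup U_j$, $\sum_j\|U_j\|^2<\infty$, and
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\Big\|v^n-\sum_{j\le k}U_j(\cdot-y_j^n)\Big\|_m=0 .
\]

\begin{lemma}\label{lem:PL}
Let $v^n\ge0$ be bounded in $H^1$ with $\nabla\cE(v^n)\to0$ and $\cE(v^n)\to\cE^*>0$. Then there is a constant $C$ such that $\cE(v^n)-\cE^*\le C\|\nabla\cE(v^n)\|^2$ for all large $n$.
\end{lemma}
\begin{proof}
It suffices to prove the estimate along a subsequence of any given subsequence. We omit the index $n$ where possible.

\emph{Step 1: decomposition.} By the weak continuity of $F$, each profile $U_j$ is a nonnegative solution. By Theorem~\ref{thm:unique}, it is zero or a translate of $Q$, so only finitely many profiles are nonzero. After relabeling and shifting the centers, we obtain $\|v-\sigma\|_m\to0$ with
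\[
\sigma:=\sum_{j=1}^kQ_j,\qquad Q_j:=Q(\cdot-y_j),\qquad R:=\min_{i\ne j}|y_i-y_j|\to\infty .
\]
We set $R=\infty$ if $k\le1$. Let $V_j:=K*Q_j^p$. By~\eqref{eq:decay}, the quantities $\|\sigma^p-\sum_jQ_j^p\|_{m/p}$, $\|\sigma^{p-1}-\sum_jQ_j^{p-1}\|_{m/(p-1)}$, and $\langle Q_i,Q_j\rangle$ for $i\ne j$ are $O(e^{-cR})$. Moreover, $\|V_iQ_j^{p-1}\|_2\le CR^{-2\kappa}$ for $i\ne j$. All terms $D(Q_i^p,Q_j^p)$ are positive, and for a closest pair they are at least $cR^{-2\kappa}$. Expanding $\cE$ and its gradient, we get $\cE(\sigma)\to k\cE(Q)$ and, for large $n$,
\begin{equation}\label{eq:inter}
\|\nabla\cE(\sigma)\|\le CR^{-2\kappa},\qquad \cE(\sigma)\le k\cE(Q)-cR^{-2\kappa}.
\end{equation}
It follows that $v=F(v)+o(1)=F(\sigma)+o(1)=\sigma+o(1)$ in $H^1$. In particular, $\cE^*=k\cE(Q)$ and $k\ge1$.

We now replace the centers by minimizers of $\|v-\sigma\|$ within distance one of the original centers. The corrections tend to zero, so the minimum is interior. Hence $w:=v-\sigma\to0$ is orthogonal to all $\partial_iQ_j$, and~\eqref{eq:inter} remains valid.

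\emph{Step 2: invertibility.} We claim that $\|w\|\le C\|w-J(\sigma)w\|$ for large $n$. Otherwise, $\hat w:=w/\|w\|$ satisfies $\hat w-J(\sigma)\hat w\to0$ along a subsequence. For $\eta\in C_c^\infty$, formula~\eqref{eq:J} and~\eqref{eq:decay} give $J(\sigma(\cdot+y_j))\eta\to J(Q)\eta$. Every weak limit of $\hat w(\cdot+y_j)$ therefore lies in $\ker(I-J(Q))$. It is also orthogonal to all $\partial_iQ$, so it vanishes by Theorem~\ref{thm:nondeg}. Thus $\hat w\to0$ in $L^2$ on balls of any fixed radius around the centers. Since
\[
(K*\sigma^p)\,\sigma^{p-2}\le C\sum_jV_j\qquad\text{and}\qquad\sigma^{p-1}\le C\sum_jQ_j^{p-1},
\]
we obtain $\langle J(\sigma)\hat w,\hat w\rangle\to0$. This contradicts $\|\hat w\|=1$.

\emph{Step 3: energy estimate.} The uniform continuity of $J$ gives $\nabla\cE(v)=\nabla\cE(\sigma)+w-J(\sigma)w+o(\|w\|)$. By Step~2 and~\eqref{eq:inter}, $\|w\|\le C\|\nabla\cE(v)\|+CR^{-2\kappa}$. Using the convexity of $\Phi$, we conclude that
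\begin{align*}
\cE(v)&\le\cE(\sigma)+\|\nabla\cE(\sigma)\|\,\|w\|+\tfrac12\|w\|^2\\
&\le\cE^*-cR^{-2\kappa}+CR^{-4\kappa}+C\|\nabla\cE(v)\|^2 .
\end{align*}
For large $n$, the two terms involving $R$ have a nonpositive sum.
\end{proof}

\begin{theorem}[global convergence]\label{thm:global}
Assume~\eqref{eq:range} and let $u^0\in H^1$ be nonnegative with $\|u^0\|=1$. Then there are $y\in\R^d$, $C>0$, and $\delta\in(0,1)$ such that the iterates~\eqref{eq:iter} satisfy
\[
\Big\|u^n-\frac{Q(\cdot-y)}{\|Q\|}\Big\|\le C\delta^n\qquad\text{for all }n\ge0 .
\]
\end{theorem}
\begin{proof}
Put $t_n:=(2p\,\Phi(u^n))^{-1/(2p-2)}$ and $v^n:=t_nu^n$. By Lemma~\ref{lem:mono}, $t_n$ decreases to a positive limit. Hence $\cE(v^n)=\frac{p-1}{2p}t_n^2$ decreases to some $\cE^*>0$. The same lemma shows that $e_n:=\cE(v^n)-\cE^*$ satisfies
\begin{equation}\label{eq:decr}
e_n-e_{n+1}\ge c\,\|u^{n+1}-u^n\|^2 .
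\end{equation}
Since $t_n^{2p-2}\langle F(u^n),u^n\rangle=1$, we have
\[
\nabla\cE(v^n)=-t_n^{2p-1}\|F(u^n)\|\,\big(u^{n+1}-\langle u^{n+1},u^n\rangle u^n\big),
\]
and thus $\|\nabla\cE(v^n)\|\le C\|u^{n+1}-u^n\|\to0$. Lemma~\ref{lem:PL} and~\eqref{eq:decr} give $e_n\le C(e_n-e_{n+1})$ for large $n$. Therefore $e_n$ decays geometrically, and by~\eqref{eq:decr} so does $\|u^{n+1}-u^n\|$. The iterates converge at a geometric rate to a nonnegative fixed point of $\phi$, which is identified by Theorem~\ref{thm:unique}.
\end{proof}

\section{Conclusion}
We have shown that the Choquard equation has a unique and nondegenerate positive solution for every Riesz kernel and every subcritical $p\ge2$. Euler's identity makes a solution the leading eigenfunction of its Jacobian. After a shift, inverse iteration on the orthogonal complement preserves monotonicity, and this yields a radial spectral gap at every positive solution. The local and global convergence theory of the nonlinear iteration then leaves room for only one solution.

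The assumption $p\ge2$ enters through the sign of the local term in $b$ and through the monotonicity of $q$ and $\theta$. The case $p<2$, as well as fractional kinetic energies, would require further ideas.

\appendix
\section{Log-concavity of the spherical Riesz kernel}

\begin{lemma}\label{lem:H}
Let $2<\alpha<d$. Then $H(t):=\int_{\Sph}(\cosh t-\omega_1)^{-\kappa}\dd\omega$ is log-concave on $\R$.
\end{lemma}
\begin{proof}
Since $2\kappa<d-2$, the function $H$ is finite and continuous on $\R$. It is even, and $H'<0$ on $(0,\infty)$. It therefore suffices to show that $y:=-H'/H>0$ is nondecreasing on $(0,\infty)$.

Up to a constant factor, $H(t)=\Psi(\cosh t)$ with
\[
\Psi(z):=\int_{-1}^1(z-s)^{-\kappa}(1-s^2)^{(d-3)/2}\dd s .
\]
For $z>1$, the $s$-derivative of $(1-s^2)^{(d-1)/2}(z-s)^{-\kappa-1}$ has integral zero over $(-1,1)$. Expanding this derivative in powers of $z-s$ gives
\[
(z^2-1)\Psi''+(3-\alpha)z\Psi'=\kappa(d-2-\kappa)\Psi .
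\]
Hence $H''=(\alpha-2)\coth(t)H'+\kappa(d-2-\kappa)H$ for $t>0$. In terms of $y$, this reads $y'=y^2+(\alpha-2)\coth(t)\,y-\kappa(d-2-\kappa)$, and so
\[
y''=\big(2y+(\alpha-2)\coth t\big)\,y'-\frac{(\alpha-2)\,y}{\sinh^2t}.
\]
Thus $y''<0$ wherever $y'<0$. If $y'(t_0)<0$ at some point, then $y'\le y'(t_0)$ on $[t_0,\infty)$, which contradicts $y>0$.
\end{proof}

\end{document}
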